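# Constant mean curvature tori in every closed or homogeneous three-manifold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every closed Riemannian three-manifold, and every homogeneous one, contains immersed tori of every sufficiently large constant mean curvature. This includes $\mathbb H^2\times\mathbb R$, $\mathrm{Nil}_3$ and $\widetilde{\mathrm{PSL}}_2(\mathbb R)$, where the construction of such tori was posed as an open problem by Fernández and Mira, and also $\mathrm{Sol}_3$. The main step is to show that infinitely many Wente tori have no Jacobi fields other than those induced by rigid motions.

## 1. Introduction

In their ICM 2010 survey, Fernández and Mira pose the following problem about the homogeneous spaces $\mathbb E(\kappa,\tau)$ [FM, §4.5]:

> "Another important problem of the theory is the construction of higher genus compact (immersed) CMC surfaces, (e.g. CMC tori) in $\mathbb E^3(\kappa,\tau)$ with $\kappa\le 0$."

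Here CMC means constant mean curvature. The best previous results are the following.

* **Space forms.** Wente [We] found CMC tori in $\mathbb R^3$, and Abresch [Ab] and Walter [Wa] made them explicit. Umehara and Yamada [UY] deformed them into $\mathbb S^3$ and $\mathbb H^3$. All CMC tori in space forms are described in [PS, Bo].
* **Other homogeneous spaces.** Examples of positive genus exist in $\mathbb S^2\times\mathbb R$ and in Berger spheres, where $\kappa>0$; see [FM, §4.1], Manzano–Torralbo [MT] and Liu–Ma [LM]. For $\kappa\le0$ there are no rotational CMC tori, and Espinar and Mira [EM] excluded weakly stable ones in $\mathrm{Nil}_3$. To my knowledge, spheres were the only known closed CMC surfaces in the four geometries named in the abstract.
* **Closed manifolds.** Ye [Ye] and Pacard–Xu [PX] construct small CMC spheres. Mazzeo and Pacard [MP] construct CMC tubes around a nondegenerate simple closed geodesic, for mean curvatures in a sequence of intervals separated by gaps. Gaia and Li [GL] obtain, for almost every mean curvature, a branched CMC surface of genus at most the Heegaard genus.

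**Theorem A.** *Let $(M,g)$ be a smooth Riemannian three-manifold without boundary whose isometry group acts with compact quotient. For example, $M$ may be closed or homogeneous. For every integer $d\ge1$ there is $H_d>0$ such that, for every $H\ge H_d$, $M$ contains at least $d$ pairwise non-congruent smoothly immersed tori of constant mean curvature $H$.*

This solves the problem of Fernández and Mira for tori. We do not treat genus at least two. The theorem needs no symmetry, genericity or curvature assumption on a closed manifold, and it has no exceptional large values of $H$. Its two restrictions are necessary: $\mathbb H^2\times\mathbb R$ contains no embedded CMC torus, and no closed CMC surface with $|H|\le1/2$.

Call a closed CMC surface in $\mathbb R^3$ *nondegenerate* if each of its Jacobi fields is the normal component of a Killing field. The symmetric Wente tori $\mathcal W_{\ell/n}$ are indexed by the rationals $\ell/n\in(1,2)$. Rossman [Ro] showed that their nullity is at least six, and studied their spectrum numerically.

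**Theorem B.** *Every Wente torus $\mathcal W_{\ell/n}$ with $4/3\le \ell/n<2$ has nullity exactly six, and is nondegenerate.*

This range includes the classical three-lobed torus $\mathcal W_{4/3}$.

**Method.** We follow the idea of Cerezo [Ce]. He starts from Euclidean surfaces with spherical curvature lines, whose Gauss equation reduces to ordinary differential equations. He then reaches a curved space by treating the ambient curvature as a parameter that passes through zero; see also [UY].

Here the parameter is the whole ambient metric. The reduction to ordinary differential equations does not survive such a deformation. We use it instead at the flat metric, to prove Theorem B. A variational reduction as in [PX, IMM] then gives Theorem A.

Producing Jacobi fields from the spectral curve is known [PS, KS]. We must show that there are no others. We do so by a contour integral in the spectral parameter, in the spirit of Krichever [Kr]. No result from integrable systems is assumed.

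**Notation.** The products $\langle\,,\rangle$ and $\times$ are extended complex bilinearly to $\mathbb C^3$, and $\mathbf e_3=(0,0,1)$. The complete elliptic integrals are $K$ and $E$.

## 2. Wente surfaces and their linear system

Let $k_*=0.9089\ldots$ be the root of $2E(k)=K(k)$. We need only
$$k_*^2>3/4,\qquad K(k_*)<5/2. \tag{1}$$
Indeed,
$$\tfrac2\pi(2E-K)=1-\tfrac34k^2-\tfrac{15}{64}k^4-\tfrac{35}{256}k^6-\cdots$$
has coefficients of decreasing size, so it is positive at $k^2=3/4$. Then Cauchy–Schwarz gives $K(k_*)=2E(k_*)\le\pi\sqrt{1-k_*^2/2}<5/2$.

Given $\rho>0$, put
$$c_2=(1-2k_*^2)\rho<0,\qquad c_1=1-c_2>1,\qquad m=2k_*\sqrt{1-k_*^2}\,\rho,\qquad \rho_j=\sqrt{c_j^2+m^2}.$$
Thus $\rho_2=\rho$. For $j=1,2$ define
$$f_j(s)=\gamma_j\,\mathrm{cn}(\sqrt{\rho_j}\,s,k_j),\qquad \gamma_j^2=\frac{\rho_j-c_j}{m},\qquad k_j^2=\frac{\rho_j-c_j}{2\rho_j}.$$
Then $k_2=k_*$, and $\gamma_1\gamma_2<1$ because $c_1>-c_2$. The function $f_j$ has period $T_j=4K(k_j)/\sqrt{\rho_j}$ and satisfies
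$$f_j'^2=\tfrac m2(1-f_j^4)-c_jf_j^2,\qquad f_j''=-(c_j+mf_j^2)f_j. \tag{2}$$
Let $w_j$ be the mean value of $c_j+mf_j^2=\rho_j(2\,\mathrm{dn}^2-1)$. The mean of $\mathrm{dn}^2$ is $E/K$, so
$$1<c_1<w_1\le\rho_1,\qquad w_2=0. \tag{3}$$

Set
$$\omega=2\,\mathrm{artanh}\big(f_1(x)f_2(y)\big),\quad C=\cosh\omega,\quad S=\sinh\omega,\quad P=\frac{f_1'}{f_1},\quad Q=\frac{f_2'}{f_2}.$$
Then $\omega_x=PS$ and $\omega_y=QS$. These are instances of the spherical curvature line condition used in [Ce]. Identities involving $P,Q$ are first understood where $S\ne0$, and then extended by continuity.

By (2), $P^2+c_1=\frac m2(f_1^{-2}-f_1^2)$ and $P'=-\frac m2(f_1^{-2}+f_1^2)$, and similarly for $Q$. Hence
$$P'=-\sqrt{(P^2+c_1)^2+m^2},\qquad Q'=-\sqrt{(Q^2+c_2)^2+m^2}, \tag{4}$$
$$P'+Q'+C(P^2+Q^2+1)=0. \tag{5}$$
Multiplying (5) by $S$ gives $\Delta\omega+SC=0$. So there is an immersion $X:\mathbb R^2\to\mathbb R^3$, with unit normal $N$ and mean curvature $1/2$, such that
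$$\mathrm I=e^{2\omega}(dx^2+dy^2),\qquad \mathrm{II}=e^{\omega}(C\,dx^2+S\,dy^2).$$
Its Jacobi fields are the solutions of
$$L\varphi:=\Delta\varphi+\cosh(2\omega)\,\varphi=0.$$

For $\zeta\in\mathbb C^*$ let $a=(\zeta+\zeta^{-1})/2$ and $b=(\zeta-\zeta^{-1})/(2i)$, so that $a^2+b^2=1$. Define $\Omega=\Omega_1dx+\Omega_2dy$ by
$$\Omega_1=(-bS,\ aC,\ \omega_y),\qquad \Omega_2=(-aS,\ -bC,\ -\omega_x).$$
For an arbitrary function $\omega$ one has
$$\partial_x\Omega_2-\partial_y\Omega_1-\Omega_1\times\Omega_2=-(\Delta\omega+SC)\,\mathbf e_3. \tag{6}$$
So for our $\omega$ the system
$$du=\Omega\times u,\qquad u:\mathbb R^2\to\mathbb C^3, \tag{7}$$
is integrable. At $\zeta=1$ its solutions are the components of constant vectors in the frame $(e^{-\omega}X_x,e^{-\omega}X_y,N)$.

**Lemma 1.** *The field*
$$Y=\big(-S(PQ+ab),\ \ P'+C(P^2+a^2),\ \ S(aQ-bP)\big)$$
*is a smooth, doubly periodic, nowhere vanishing solution of (7). Moreover $Y_3=a\omega_y-b\omega_x$, and*
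$$\langle Y,Y\rangle=R:=(a^2-c_1)^2+m^2=(b^2-c_2)^2+m^2.$$

*Proof.* The functions $SPQ$, $(C-1)P^2$ and $P'+P^2=-c_1-mf_1^2$ are smooth, so $Y$ is smooth. By (5), we also have $Y_2=-Q'-C(Q^2+b^2)$. Using both expressions for $Y_2$,
$$Y_x=\big(-CSP(PQ+ab)-SP'Q,\ -S^2P(Q^2+b^2),\ CSP(aQ-bP)-bSP'\big)=\Omega_1\times Y,$$
$$Y_y=\big(-CSQ(PQ+ab)-SPQ',\ S^2Q(P^2+a^2),\ CSQ(aQ-bP)+aSQ'\big)=\Omega_2\times Y.$$
Thus $\langle Y,Y\rangle$ is constant in $(x,y)$. At a point where $f_1=f_2=0$ we have $Y=(\pm m,\,a^2-c_1,\,0)$. This gives the value of the constant and shows that $Y$ is a nonzero solution. ∎

## 3. Monodromy and closing conditions

Let $\Phi$ be the fundamental matrix of (7) with $\Phi(0,0)=1$. Put
$$A_1=\Phi(T_1,0),\qquad A_2=\Phi(0,T_2),\qquad Y^\circ=Y(0,0),\qquad \mathcal Kv=Y^\circ\times v.$$
The matrices $A_j\in SO(3,\mathbb C)$ commute, fix $Y^\circ$, and are holomorphic in $\zeta$. Also
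$$\mathcal K^2v=\langle Y^\circ,v\rangle Y^\circ-Rv,\qquad \mathcal K^3=-R\,\mathcal K. \tag{8}$$
For $s\in\mathbb C\setminus i\mathbb R$ define the holomorphic functions
$$t_j(s)=s\int_0^{T_j}\frac{f_j^2}{f_j'^2+s^2f_j^2}.$$

**Lemma 2.** *If $a\notin i\mathbb R$, then $A_1=\exp(t_1(a)\mathcal K)$. If $b\notin i\mathbb R$, then $A_2=\exp(t_2(b)\mathcal K)$.*

*Proof.* By continuity we may assume that $a,b\notin i\mathbb R$ and $R\neq0$. The function
$$D:=Y_1^2+Y_3^2=S^2(P^2+a^2)(Q^2+b^2)=\frac{4(f_1'^2+a^2f_1^2)(f_2'^2+b^2f_2^2)}{(1-f_1^2f_2^2)^2}$$
has a doubly periodic logarithm, because each factor in the numerator avoids $(-\infty,0]$.

Let $\nu^2=R$. The vector
$$v=(Y_1Y_2+i\nu Y_3,\ -D,\ Y_2Y_3-i\nu Y_1)$$
spans the eigenline $Y\times v=-i\nu v$. Since $Y$ solves (7), a nonzero solution $u$ that starts in this eigenline stays in it.

We have $QY_3-bY_1=aS(Q^2+b^2)$, $PY_3+aY_1=-bS(P^2+a^2)$ and $D=R-Y_2^2$. The second component of (7) therefore gives
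$$\frac{\partial_xu_2}{u_2}=\frac{\omega_yv_1+bSv_3}{v_2}=\frac{D_x}{2D}-\frac{i\nu a}{P^2+a^2},\qquad
\frac{\partial_yu_2}{u_2}=\frac{-\omega_xv_1+aSv_3}{v_2}=\frac{D_y}{2D}-\frac{i\nu b}{Q^2+b^2}.$$
So $A_1$ and $A_2$ act on the eigenline by $e^{-i\nu t_1(a)}$ and $e^{-i\nu t_2(b)}$. This holds for both signs of $\nu$, and $A_jY^\circ=Y^\circ$. ∎

**Lemma 3.** *Let $r_j(z)=(z-c_j)^2+m^2$. Then*
$$r_j(s^2)\,t_j'(s)+2s(s^2-c_j)\,t_j(s)=T_j(s^2-w_j). \tag{9}$$

*Proof.* We treat $j=1$; the other case is identical. Put $z=s^2$, $\tilde z=-P^2$, $\nu^2=r_1(z)$ and $F(z)=z\,r_1(z)$. By (4),
$$\nu\,\partial_s\frac{s\nu}{P^2+s^2}+\partial_x\frac{PP'}{P^2+s^2}
=\frac{F'(z)+F'(\tilde z)}{z-\tilde z}-2\,\frac{F(z)-F(\tilde z)}{(z-\tilde z)^2}=z-\tilde z.$$
The last equality holds for every monic cubic. Substituting $P^2=-c_1-mf_1^2-P'$ gives
$$\nu\,\partial_s\frac{s\nu f_1^2}{f_1'^2+s^2f_1^2}=s^2-c_1-mf_1^2-\partial_x\frac{f_1f_1'(s^2-c_1-mf_1^2)}{f_1'^2+s^2f_1^2}.$$
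Integrate over a period. ∎

Let $\mathcal G_j$ be $\mathbb C$ minus $(-\infty,0]$ and the two rays $\{c_j+i\eta:|\eta|\ge m\}$. Using principal square roots, define on $\mathcal G_j$
$$\nu_j=\sqrt{r_j},\qquad p_j(z)=\nu_j(z)\,t_j(\sqrt z).$$
Write $z_1=a^2$ and $z_2=b^2$. By Lemma 2, the eigenvalues of $A_j$ are $1$ and $e^{\pm ip_j(z_j)}$. Thus
$$\operatorname{tr}A_j=1+2\cos p_j(z_j). \tag{10}$$
By continuity, this also holds for the one-sided boundary values of $p_j$.

The function $f_j'/f_j$ runs through $\mathbb R$ twice per period. So (4) gives
$$p_j(z)=4\sqrt z\,\nu_j(z)\int_0^\infty\frac{d\xi}{(\xi^2+z)\sqrt{(\xi^2+c_j)^2+m^2}}. \tag{11}$$
From (11) and (9),
$$p_j(0^+)=2\pi,\qquad p_j'(z)=\frac{T_j(z-w_j)}{2\sqrt z\,\nu_j(z)}. \tag{12}$$

Define $\theta=\theta(\rho)=p_1(1)$, a continuous function of $\rho$. It satisfies
$$0<\theta<\pi\rho,\qquad \theta<2\pi,\qquad \lim_{\rho\to\infty}\theta=2\pi. \tag{13}$$
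Indeed, $\nu_1(1)=\rho$ and $c_1>1$, so (11) gives $0<\theta<4\rho\int_0^\infty(\xi^2+1)^{-2}d\xi=\pi\rho$. By (12) and (3), $0<2\pi-\theta\le T_1\rho_1/m$. This bound is $O(\rho^{-1/2})$ as $\rho\to\infty$, since $k_1^2<1/2$. In particular, $\theta$ takes every value in $(0,2\pi)$.

The next lemma is known [Ab, Wa]. We prove it to fix the normalization.

**Lemma 4.** *We have $X(x,y+T_2)=X(x,y)$. The point $X(x+T_1,y)$ is obtained from $X(x,y)$ by a fixed rotation of angle $\theta$.*

*Proof.* The two shifts preserve $\mathrm I$ and $\mathrm{II}$, so they are induced by commuting rigid motions $G_1,G_2$. In the frame at the origin, their linear parts are the matrices $A_j^{-1}$ at $\zeta=1$.

Let $\mathbf y\in\mathbb R^3$ be the constant vector whose frame components are $Y|_{\zeta=1}$. By Lemma 2, the linear part of $G_1$ is a rotation of angle $\theta\in(0,2\pi)$ about $\mathbf y$. Since $p_2(0^+)=2\pi$, the motion $G_2$ is a translation. It commutes with $G_1$, so it is parallel to $\mathbf y$.

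On a line where $f_1=0$ we have $\langle X_y,\mathbf y\rangle=Y_2=c_2+mf_2^2$, which has mean $w_2=0$. So $G_2$ is the identity. On the line $y=0$ we have $\langle X_x,\mathbf y\rangle=e^\omega Y_1=0$. So $G_1$ does not translate along its axis. ∎

Suppose that $\theta/2\pi$ is rational with denominator $n$. Then $X$ descends to $\mathbb R^2/(nT_1\mathbb Z\times T_2\mathbb Z)$. Its quotient by the full period lattice of $X$ is the Wente torus $\mathcal W_{\ell/n}$, where $\ell/n=1+\theta/2\pi$ in the notation of [Wa, Ro].

By (13), the condition $\ell/n\ge4/3$ implies $\rho>2/3$. **From now on we assume $\rho>2/3$.**

## 4. Locating the resonances

We now find the values of $\zeta$ at which (7) has a bounded, $y$-periodic solution orthogonal to $Y$. Non-real values of $a^2$ are excluded by the following observation. Away from the zeros of $R$, such solutions are unbounded in $x$ if $\operatorname{Re}a^2\le c_1$, and unbounded in $y$ if $\operatorname{Re}a^2\ge c_1$.

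**Lemma 5.** *We have $\operatorname{tr}A_j\notin[-1,3]$ in each of the following cases:*

1. *$z_j$ is real and negative;*
2. *$z_j\notin\mathbb R$, $\operatorname{Re}z_j\le c_j$ and $z_j\ne c_j\pm im$.*

*Proof.* Drop the index $j$ and put $h=-\operatorname{Im}p$. By (10) and complex conjugation, it suffices to show that $h>0$ at the stated points with $\operatorname{Im}z\ge0$. We take boundary values from above on the negative axis, and from the left on the vertical ray. They exist by (12). Recall that $w\ge0$.

On $[0,\infty)$ we have $h=0$. For $s>0$, (12) gives
$$\frac d{ds}h(-s)=\frac{T(s+w)}{2\sqrt s\,\nu(-s)}>0.$$
This proves case 1.

Next let $z=c+i\eta$. We have $h(c)\ge0$, and $h(c+im)=0$ because $\nu$ vanishes there. For $0<\eta<m$, $\nu$ is positive and
$$\frac{dh}{d\eta}=\frac{T}{2\nu}\Big(\frac w{|z|}-1\Big)\operatorname{Re}\sqrt z.$$
This derivative vanishes at most once, and can change sign only from positive to negative. Hence $h>0$ for $0<\eta<m$.

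For $\eta>m$ the boundary value of $\nu$ is $-i|\nu|$. Therefore
$$\frac{dh}{d\eta}=\frac{T}{2|\nu|}\Big(1+\frac w{|z|}\Big)\operatorname{Im}\sqrt z>0,$$
and $h>0$ there too.

Finally consider the quadrant $\{\operatorname{Re}z<c,\ \operatorname{Im}z>0\}$. The function $h$ is harmonic in it, continuous on its closure, and nonnegative on its boundary. At infinity in the quadrant, $\nu=(c-z)(1+O(|z|^{-2}))$. So $p=-T\sqrt z+O(1)$ and $h\to+\infty$. The minimum principle gives $h>0$ in the quadrant. ∎

**Proposition 6.** *Suppose that $R(\zeta)\neq0$ and $|\chi|=1$, and that some $v\neq0$ satisfies*
$$\langle Y^\circ,v\rangle=0,\qquad A_1v=\chi v,\qquad A_2v=v.$$
*Then $\zeta=\pm1$ and $\chi\in\{e^{i\theta},e^{-i\theta}\}$.*

*Proof.* Since $R\ne0$, we have $\mathbb C^3=\mathbb CY^\circ\oplus(Y^\circ)^\perp$, and $A_j$ has determinant one on the second summand. Thus $\operatorname{tr}A_1=1+\chi+\bar\chi\in[-1,3]$ and $\operatorname{tr}A_2=3$.

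Because $z_1+z_2=1=c_1+c_2$, at least one $j$ has $\operatorname{Re}z_j\le c_j$. Lemma 5 then forces $z_1,z_2\in[0,1]$.

Suppose $z_2>0$. Since $c_2<0$, we have $\nu_2\ge\rho$ on $[0,1]$. By (12), (1) and $\rho>2/3$,
$$0<p_2(z_2)-2\pi=T_2\int_0^{\sqrt{z_2}}\frac{s^2\,ds}{\nu_2(s^2)}\le\frac{T_2}{3\rho}<\frac{10}{3}\Big(\frac32\Big)^{3/2}<2\pi.$$
This contradicts $\operatorname{tr}A_2=3$. Hence $b=0$, so $\zeta=\pm1$ and $p_1(z_1)=\theta$. ∎

## 5. Proof of Theorem B

Let $|\chi|=1$. Call a function or form $\psi$ *$\chi$-periodic* if
$$\psi(x+T_1,y)=\chi\,\psi(x,y),\qquad \psi(x,y+T_2)=\psi(x,y).$$
Let $\mathcal J_\chi$ be the space of complex $\chi$-periodic solutions of $L\varphi=0$.

**Proposition 7.** *The space $\mathcal J_1$ is spanned by $\omega_x$ and $\omega_y$. For $\chi\ne1$,*
$$\dim\mathcal J_\chi\le2\,\#\{\sigma\in\{1,-1\}:\chi=e^{i\sigma\theta}\}.$$

*Proof.* Fix $\varphi\in\mathcal J_\chi$. If $\chi=1$, we may assume that $\varphi$ is real. Let $B=B_1dx+B_2dy$ be the variation of $\Omega$ when $\omega$ varies by $\varphi$:
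$$B_1=(-bC\varphi,\ aS\varphi,\ \varphi_y),\qquad B_2=(-aC\varphi,\ -bS\varphi,\ -\varphi_x).$$
Linearizing (6) shows that $L\varphi=0$ is the integrability condition of
$$dU=\Omega\times U+B. \tag{14}$$
We will construct a $\chi$-periodic solution $U$, meromorphic in $\zeta$, and recover $\varphi$ from its poles.

Let $U^0$ be the solution of (14) with $U^0(0,0)=0$. Put $\delta_1=U^0(T_1,0)$ and $\delta_2=U^0(0,T_2)$. These are holomorphic in $\zeta$, and
$$U^0(x+T_1,y)=\chi U^0(x,y)+\Phi(x,y)\delta_1,\qquad U^0(x,y+T_2)=U^0(x,y)+\Phi(x,y)\delta_2.$$
Computing $U^0(T_1,T_2)$ in two ways gives
$$(\chi-A_1)\delta_2=(1-A_2)\delta_1. \tag{15}$$
The solution $U=U^0+\Phi v$ is $\chi$-periodic exactly when
$$(\chi-A_1)v=\delta_1,\qquad(1-A_2)v=\delta_2. \tag{16}$$

**Step 1: the component along $Y$.** Every solution of (14) satisfies
$$d\langle Y,U\rangle=\langle Y,B\rangle=(\varphi_yY_3-\varphi\,\partial_yY_3)\,dx+(\varphi\,\partial_xY_3-\varphi_xY_3)\,dy.$$
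Since $Y_3=a\omega_y-b\omega_x$, this form equals $a\alpha+b\beta$, where $\alpha,\beta$ are closed $\chi$-periodic forms independent of $\zeta$. We claim that they have $\chi$-periodic primitives $F_\alpha,F_\beta$.

Suppose first that $\chi\neq1$. There is a unique constant of integration for which $F(x+T_1,y)=\chi F(x,y)$. The constant $F(x,y+T_2)-F(x,y)$ then equals $\chi$ times itself, so it vanishes.

Now let $\chi=1$. Let $\alpha_j,\beta_j\in\mathbb R$ be the periods of $\alpha,\beta$, so that $\langle Y^\circ,\delta_j\rangle=a\alpha_j+b\beta_j$. Take a zero of $R$. There $a^2-c_1=c_2-b^2=\pm im$, so $a^2$ and $b^2$ are not real. By (9) and $w_2=0$,
$$t_1(a)=\frac{T_1(a^2-w_1)}{2a(a^2-c_1)}\neq0,\qquad t_2(b)=-\frac{T_2\,b}{2(a^2-c_1)}. \tag{17}$$
Apply $\mathcal K$ to (15). By Lemma 2 and (8), we obtain $t_1(a)\langle Y^\circ,\delta_2\rangle=t_2(b)\langle Y^\circ,\delta_1\rangle$. That is,
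$$T_1(a^2-w_1)(a\alpha_2+b\beta_2)+T_2\,ab\,(a\alpha_1+b\beta_1)=0.$$
The same relation holds with $-b$ in place of $b$, because $1/\zeta$ is also a zero of $R$. Hence
$$T_1(a^2-w_1)\alpha_2+T_2(1-a^2)\beta_1=0,\qquad T_1(a^2-w_1)\beta_2+T_2a^2\alpha_1=0.$$
The numbers $1$ and $a^2$ are linearly independent over $\mathbb R$, and $w_1\notin\{0,1\}$. So all four periods vanish, which proves the claim. In this case we normalize $F_\alpha$ and $F_\beta$ to vanish at the origin.

**Step 2: a meromorphic solution.** We find a solution $v(\zeta)$ of (16), meromorphic on $\mathbb C^*$, such that
$$\langle Y,U\rangle=aF_\alpha+bF_\beta. \tag{18}$$
Note that $\operatorname{tr}A_1$ is not constant, by (10) and (12).

If $\chi\ne1$, take $v=(\chi-A_1)^{-1}\delta_1$. The second equation in (16) follows from (15). Equation (18) follows from the uniqueness of $\chi$-periodic primitives.

If $\chi=1$, Step 1 gives $\delta_1,\delta_2\in(Y^\circ)^\perp$. For $\zeta$ outside a discrete set, $R\ne0$ and $1-A_1$ is invertible on $(Y^\circ)^\perp$. Let $v$ be the solution of $(1-A_1)v=\delta_1$ in that plane. It is meromorphic, since it equals $(1-A_1+Y^\circ Y^{\circ\mathsf T})^{-1}\delta_1$. Again (15) gives the second equation in (16). Equation (18) holds because it holds at the origin.

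At a pole $\zeta_0$ of $v$, the leading Laurent coefficient $v_*\neq0$ satisfies $A_1v_*=\chi v_*$, $A_2v_*=v_*$ and $\langle Y^\circ,v_*\rangle=0$, by (16) and (18). If $R(\zeta_0)=0$, then $A_1$ is unipotent by Lemma 2, so $\chi=1$. Otherwise Proposition 6 applies. Therefore:

* if $\chi=1$, all poles are zeros of $R$;
* if $\chi\ne1$, the only possible poles are $\zeta=\pm1$.

Away from these finitely many points, $U$ is a $\chi$-periodic solution of (14) and (18).

**Step 3: a residue formula.** We claim that
$$\lim_{\zeta\to\infty}U_3=-i\varphi,\qquad\lim_{\zeta\to0}U_3=i\varphi. \tag{19}$$
Let $\zeta\to\infty$. All estimates below are uniform in $(x,y)$, because $|\chi|=1$.

Choose the root $\nu=\sqrt R\sim\zeta^2/4$ and put $\mathbf n=Y/\nu$. Then $\mathbf n=(iS,C,0)+O(|\zeta|^{-1})$ in $C^1$. From the definitions,
$$\Omega=\tfrac\zeta2\,\mathbf n\,(dx+i\,dy)+O(1),\qquad B=\Omega\times(i\varphi\,\mathbf e_3)+O(1).$$
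Write $\nabla=d-\Omega\times$ and $V=U+i\varphi\,\mathbf e_3$. Then $\nabla V=O(1)$. By (18), $\langle V,\mathbf n\rangle=O(|\zeta|^{-1})$.

The doubly periodic fields
$$\mathbf n_\pm=\mathbf e_3-\langle\mathbf n,\mathbf e_3\rangle\mathbf n\mp i\,\mathbf n\times\mathbf e_3$$
are bounded in $C^1$ and bounded away from zero. They satisfy $\mathbf n\times\mathbf n_\pm=\pm i\,\mathbf n_\pm$. Since $\nabla\mathbf n=0$, these eigenlines are parallel. Hence
$$\nabla\mathbf n_\pm=-\vartheta_\pm\mathbf n_\pm,\qquad\vartheta_\pm=\pm\tfrac{i\zeta}2(dx+i\,dy)+O(1).$$
So $V_\pm=\langle V,\mathbf n_\pm\rangle$ satisfies $dV_\pm=-\vartheta_\pm V_\pm+O(1)$.

The function $|V_\pm|$ is doubly periodic. At a maximum point,
$$0=\tfrac12\,d|V_\pm|^2=-(\operatorname{Re}\vartheta_\pm)|V_\pm|^2+O(|V_\pm|).$$
The real covector $\operatorname{Re}\vartheta_\pm$ has length $|\zeta|/2+O(1)$. Therefore $\max|V_\pm|=O(|\zeta|^{-1})$.

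Since $\mathbf e_3=\frac12(\mathbf n_++\mathbf n_-)+\langle\mathbf n,\mathbf e_3\rangle\mathbf n$, we get $V_3\to0$. This is the first limit in (19). The second follows from the same argument with $(\zeta,i)$ replaced by $(\zeta^{-1},-i)$.

The residue theorem on large annuli now gives
$$-2i\varphi=\sum_{\zeta_0\in\mathbb C^*}\operatorname*{Res}_{\zeta=\zeta_0}\frac{U_3}{\zeta}. \tag{20}$$

**Step 4: the case $\chi=1$.** Let $\zeta_0$ be a zero of $R$. It is simple, because $dR/d\zeta=4iab(a^2-c_1)/\zeta$. Near $\zeta_0$, Lemma 2 gives
$$A_1-1=\Big(\sum_{k\ge1}\frac{t_1(a)^k}{k!}\mathcal K^{k-1}\Big)\mathcal K.$$
The bracket is invertible near $\zeta_0$, because at $\zeta_0$ the matrix $\mathcal K$ is nilpotent and $t_1(a)\ne0$ by (17). So $\mathcal Kv$ is holomorphic near $\zeta_0$. By (8), so is $Rv=-\mathcal K^2v$.

Thus $v$ has at most a simple pole, with residue in $\ker\mathcal K=\mathbb CY^\circ$. The residue of $U_3$ is therefore a constant multiple of $Y_3=a\omega_y-b\omega_x$. By (20), $\varphi$ lies in the span of $\omega_x$ and $\omega_y$. Both functions belong to $\mathcal J_1$, by differentiating $\Delta\omega+SC=0$.

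**Step 5: the case $\chi\ne1$.** Replacing $\zeta$ by $-\zeta$ multiplies $\Omega$ and $B$ by the rotation $\operatorname{diag}(-1,-1,1)$. The $\chi$-periodic solution of (14) is unique for generic $\zeta$, so $U_3$ is even in $\zeta$.

If $v$ is holomorphic at $\zeta=1$, then $U_3$ has no poles, and (20) gives $\varphi=0$. So the linear map sending $\varphi$ to the principal part of $v$ at $\zeta=1$ is injective.

By the Smith normal form, the principal parts of germs $v$ with $(\chi-A_1)v$ holomorphic form a space of dimension
$$\operatorname{ord}_{\zeta=1}\det(\chi-A_1)=\operatorname{ord}_{\zeta=1}\big(\chi-e^{ip_1(a^2)}\big)\big(\chi-e^{-ip_1(a^2)}\big).$$
By (12) and (3), $p_1'(1)\ne0$. Also $a^2-1=-b^2$ has a double zero at $\zeta=1$. So each of the two factors is either nonzero at $\zeta=1$ or vanishes there to order exactly two. This gives the stated bound. ∎

*Proof of Theorem B.* The complexified kernel of $L$ on $\mathbb R^2/(nT_1\mathbb Z\times T_2\mathbb Z)$ is $\bigoplus_{\chi^n=1}\mathcal J_\chi$. By Proposition 7 its dimension is at most $2+4=6$. The same bound holds on the quotient $\mathcal W_{\ell/n}$.

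Suppose that a Euclidean Killing field has zero normal component. It then induces a conformal vector field on the torus, which must be constant, and which annihilates $\omega$. Since $\omega_x$ and $\omega_y$ are linearly independent, this vector field is zero. So the Killing field vanishes along a surface, and hence identically. The Killing fields therefore give six independent Jacobi fields, and these span the kernel. ∎

## 6. Deforming the ambient metric

**Proposition 8.** *Let $X:\Sigma\to\mathbb R^3$ be a nondegenerate closed immersed surface of mean curvature $1/2$, and let $M$ be as in Theorem A. For every sufficiently small $\varepsilon>0$ there is a smooth immersion $\Sigma\to M$ of constant mean curvature $1/(2\varepsilon)$. In suitable normal coordinates, rescaled by $1/\varepsilon$, these immersions converge to $X$ in $C^2$ as $\varepsilon\to0$.*

*Proof.* Fix a ball $\mathbb B\subset\mathbb R^3$, centred at $0$, that contains $X(\Sigma)$ in its interior. Let $\mathcal F$ be the bundle of orthonormal frames $e:\mathbb R^3\to T_pM$. For small $\varepsilon$, define on $\mathbb B$
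$$\iota_{\varepsilon,e}(q)=\exp_p(\varepsilon\,eq),\qquad g_{\varepsilon,e}=\varepsilon^{-2}\iota_{\varepsilon,e}^*g.$$
These metrics extend smoothly to $\varepsilon=0$, where they are Euclidean. They do not change when $e$ is moved by an isometry of $M$. Modulo isometries $\mathcal F$ is compact, so all estimates below are uniform in $e$.

For an immersion $\widetilde X:\Sigma\to\mathbb B$ near $X$, set
$$\mathcal E_{\varepsilon,e}(\widetilde X)=\operatorname{Area}_{g_{\varepsilon,e}}(\widetilde X)+\int_\Sigma\widetilde X^*\mu,$$
where $d\mu$ is the volume form of $g_{\varepsilon,e}$ and $\Sigma$ is oriented by $N$. By Stokes' theorem, the choice of $\mu$ does not matter. The first variation along a field $Z$ is
$$\int_\Sigma(1-2\widetilde H)\langle Z,\widetilde N\rangle\,d\widetilde A, \tag{21}$$
with all quantities computed in $g_{\varepsilon,e}$.

*Solving modulo the kernel.* Let $dA$ be the Euclidean area element of $X$, and let $\mathcal J$ be its space of Jacobi fields. For $\widetilde X=X+uN$ define
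$$G(\varepsilon,e,u)=(1-2\widetilde H)\,\langle N,\widetilde N\rangle\,\frac{d\widetilde A}{dA}.$$
For small $u\in C^{2,1/2}(\Sigma)$, this is a smooth map into $C^{0,1/2}(\Sigma)$. It vanishes at $(0,e,0)$, where its $u$-derivative is minus the Jacobi operator. That operator is an isomorphism between the $L^2(dA)$-orthogonal complements of $\mathcal J$ in the two Hölder spaces.

The implicit function theorem gives a unique small $u=u(\varepsilon,e)$ such that
$$u\perp\mathcal J,\qquad G(\varepsilon,e,u)\in\mathcal J.$$
It is smooth in $(\varepsilon,e)$, and $u(0,e)=0$. By uniqueness, $u$ depends only on the metric $g_{\varepsilon,e}$.

*Choosing the frame.* The smooth function
$$\mathcal R_\varepsilon(e)=\mathcal E_{\varepsilon,e}\big(X+u(\varepsilon,e)N\big)$$
on $\mathcal F$ is invariant under isometries. So it attains a maximum at some frame $e_\varepsilon$, which we may take in a fixed compact set. We show that $G=0$ there.

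Let $Z(q)=v+\Lambda q$ be a Euclidean Killing field, with $\Lambda$ skew-symmetric. Define a curve of frames $e(s)$ by parallel transporting $e_\varepsilon$ along $s\mapsto\exp(s\varepsilon\,e_\varepsilon v)$ and then composing with $\exp(s\Lambda)$. On a slightly smaller ball, the maps
$$\psi_s=\iota_{\varepsilon,e_\varepsilon}^{-1}\circ\iota_{\varepsilon,e(s)}$$
are orientation-preserving isometries from $g_{\varepsilon,e(s)}$ to $g_{\varepsilon,e_\varepsilon}$. They have the form
$$\psi_s(q)=\varepsilon^{-1}\Psi\big(s\varepsilon v,\ \varepsilon\exp(s\Lambda)q\big),$$
where $\Psi$ is smooth, depends smoothly on the frame, and satisfies $\Psi(v,0)=v$ and $\Psi(0,q)=q$. Hence
$$Z_\varepsilon:=\partial_s\psi_s|_{s=0}=Z+O(\varepsilon).$$

Put $u_s=u(\varepsilon,e(s))$. Then $\mathcal R_\varepsilon(e(s))=\mathcal E_{\varepsilon,e_\varepsilon}\big(\psi_s\circ(X+u_sN)\big)$. Differentiating at $s=0$ and using (21), we get
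$$0=\int_\Sigma G\left(\partial_su_s|_{s=0}+\frac{\langle Z_\varepsilon,\widetilde N\rangle}{\langle N,\widetilde N\rangle}\right)dA.$$
The first term contributes nothing, because $G\in\mathcal J$ and $\partial_su_s\perp\mathcal J$. The second converges uniformly to the Euclidean normal component $\langle Z,N\rangle$ as $\varepsilon\to0$.

By nondegeneracy, there are finitely many $Z$ whose normal components form a basis of $\mathcal J$. So $G\in\mathcal J$ is orthogonal to a small perturbation of a basis of $\mathcal J$. For small $\varepsilon$ this forces $G=0$.

Thus $X+uN$ has mean curvature $1/2$ in $g_{\varepsilon,e_\varepsilon}$, and it is smooth by elliptic regularity. Its image under $\iota_{\varepsilon,e_\varepsilon}$ has mean curvature $1/(2\varepsilon)$ in $M$. ∎

*Proof of Theorem A.* By (13), we can choose $d$ distinct values of $\rho$ with $\theta(\rho)/2\pi\in\mathbb Q\cap[1/3,1)$. The corresponding Wente tori are nondegenerate by Theorem B. Proposition 8, with $\varepsilon=1/(2H)$, gives $d$ immersed tori of mean curvature $H$ in $M$ for every large $H$.

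As $H\to\infty$, the congruence invariant $\max|\mathrm{II}|^2/(4H^2)$ of each torus converges to $(1+e^{4\max\omega})/2$. Evaluating (4) and (5) at the origin gives $\cosh(\max\omega)=\rho_1+\rho_2$, which is strictly increasing in $\rho$. So the $d$ limits are distinct, and the tori are pairwise non-congruent for large $H$. ∎
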